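\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\HK}{\mathcal Z}
\newcommand{\B}{\mathcal B}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fL}{\mathfrak L}
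\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title[Optimal seminorms for commuting transformations]{Optimal seminorms for all pairwise independent polynomial averages of commuting transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal Host--Kra order, in each coordinate, for every average $\frac1N\sum_{n\le N}T_1^{p_1(n)}f_1\cdots T_\ell^{p_\ell(n)}f_\ell$ with commuting transformations and pairwise independent polynomials. These are exactly the families for which some finite order suffices. The optimal order is the largest degree that occurs in an explicit kind of polynomial identity. It can be computed by an algorithm, and it is attained by commuting unipotent automorphisms of a nilmanifold. No ergodicity is assumed.

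As consequences, we characterize the families for which the first-order factors are characteristic, and we list the optimal orders of all triples. Up to permutation they are $(0,0,0)$, $(1,1,1)$, $(4,2,2)$ and $(4,4,4)$. The main new tool is a construction of field derivations which act as logarithms of the transformations. It replaces the common nilpotent group that a general commuting system lacks.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and main question}
A \emph{system} is a standard probability space $(X,\mathcal X,\mu)$ with commuting invertible measure-preserving transformations $T_1,\dots,T_\ell$. Let $p_1,\dots,p_\ell\in\Z[t]$ be nonzero polynomials with $p_j(0)=0$. By Walsh's theorem \cite{Walsh}, the averages
\begin{equation}\label{eq:avg}
A_N(f_1,\dots,f_\ell)=\frac1N\sum_{n=1}^N\prod_{j=1}^\ell T_j^{p_j(n)}f_j,\qquad f_j\in L^\infty(\mu),
\end{equation}
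converge in $L^2(\mu)$. A factor $\mathcal A$ is \emph{characteristic at $i$} if the limit vanishes whenever $\E(f_i\mid\mathcal A)=0$. For $k\ge1$, let $\HK_k(T)$ be the Host--Kra factor of order $k$, so that $\E(f\mid\HK_k(T))=0$ exactly when $\|f\|_{U^{k+1}(T)}=0$. Throughout the paper, $\HK_0(T)$ denotes the \emph{rational Kronecker factor}.

When all $T_j$ are equal and the $p_j$ are distinct, some Host--Kra factor is characteristic \cite{HKpoly,LeibConv}. The search for the smallest one was taken up by Bergelson, Leibman and Lesigne \cite{BLL}, by Frantzikinakis \cite{Fr}, who settled the case of three polynomials, and by Leibman \cite{LeibDiag}. Kuca \cite{Kuca} proposed to read off the answer from identities $\sum_jQ_j(x+p_j(y))=0$, and proved this for homogeneous progressions. These works rest on the reduction of the whole system to one nilmanifold.

For commuting transformations no such reduction is available. Chu, Frantzikinakis and Host \cite{CFH} showed that the factors $\HK_s(T_j)$ are characteristic for some $s$ when the degrees are distinct. Frantzikinakis and Kuca \cite{FK} proved that this holds in every system if and only if the $p_j$ are pairwise linearly independent. They also showed that $\HK_0(T_j)$ suffices for linearly independent families. Their general value of $s$ comes from PET induction and seminorm smoothing, and carries no claim of optimality.

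Kuca \cite[Problem~36]{Survey} asked for the optimal orders for $t,t^2,t^2+t$. Liu \cite{Liu} recently found them to be $4,2,2$. His proof first reduces the average to polynomial phases, which requires a rank condition on the family, and then analyses one particular identity. As far as we know, this is the only linearly dependent family whose optimal orders for all commuting systems have been published.

In this paper we find the optimal orders for every pairwise independent family.

\subsection{Relations and the optimal order}
Put $p_0=0$ and $[\ell]=\{1,\dots,\ell\}$. For $r\ge1$, consider variables $x=(x_{a,j})_{a\in[r],j\in[\ell]}$ and $y=(y_1,\dots,y_r)$. We think of $x$ as $r$ points in $\ell$-dimensional space. Write $x+p_j(y)e_j$ for the array obtained by adding $p_j(y_a)$ to $x_{a,j}$ for each $a$. For $j=0$ this is $x$.

\begin{definition}\label{def:rel}
An \emph{$r$-point relation} is a tuple $Q_0,\dots,Q_\ell\in\Q[x]$ with
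\begin{equation}\label{eq:rel}
\sum_{j=0}^\ell Q_j\bigl(x+p_j(y)e_j\bigr)=0.
\end{equation}
Let $\deg_i$ denote the total degree in $x_{1,i},\dots,x_{r,i}$. For $i\in[\ell]$, let $\kappa_i$ be the supremum of $\deg_iQ_i$ over all $r$ and all $r$-point relations.
\end{definition}

One-point relations are the commuting analogue of the identities in \cite{Kuca}, and they describe the obstructions that come from polynomial phases. Further points, each with its own parameter $y_a$, account for commutators in nilpotent groups.

\begin{thmx}\label{thm:main}
Let $p_1,\dots,p_\ell\in\Z[t]$ be nonzero and pairwise linearly independent, with zero constant terms. For $i\in[\ell]$ and $k\ge0$, the following are equivalent.
\begin{enumerate}[\rm(i)]
\item The factor $\HK_k(T_i)$ is characteristic at $i$ in every system.
\item The factor $\HK_k(T_i)$ is characteristic at $i$ whenever $T_1,\dots,T_\ell$ are commuting unipotent automorphisms of a nilmanifold.
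\item $\kappa_i\le k$.
\end{enumerate}
The number $\kappa_i$ is finite, is attained with $r=\max(1,\ell-2)$, and can be computed by an algorithm from the coefficients of the $p_j$.
\end{thmx}

Thus, when $\kappa_i\ge1$, the optimal seminorm for $f_i$ is $U^{\kappa_i+1}(T_i)$. The same orders suffice along the primes; see Corollary~\ref{cor:primes}. The theorem concerns the class of all commuting systems. On a subclass, such as $T_1=\dots=T_\ell$, the optimal order can be smaller, and we do not determine it.

\subsection{Explicit orders}
Let $V=\spn_\Q\{p_1,\dots,p_\ell\}$. The first corollary decides when order one is enough.

\begin{corx}\label{cor:kron}
For a family as in Theorem~\ref{thm:main}, let $J$ be the set of $j$ such that $p_j$ lies in the span of the other polynomials. The factors $\HK_1(T_1),\dots,\HK_1(T_\ell)$ are characteristic in every system if and only if the squares $p_j^2$, $j\in J$, are linearly independent modulo $V$.
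\end{corx}

The second is the commuting counterpart of the classification in \cite{Fr}.

\begin{corx}\label{cor:three}
For three polynomials as in Theorem~\ref{thm:main}, the optimal orders $(\kappa_1,\kappa_2,\kappa_3)$ are, up to relabelling,
\begin{enumerate}[\rm(i)]
\item $(0,0,0)$ if $\dim V=3$;
\item $(1,1,1)$ if $\dim V=2$ and $V$ is not of the form $\spn\{f,f^2\}$;
\item $(4,2,2)$ if $V=\spn\{f,f^2\}$ and $p_1$ is proportional to $f$;
\item $(4,4,4)$ if $V=\spn\{f,f^2\}$ and no $p_j$ is proportional to $f$.
\end{enumerate}
In particular, the seminorms $U^5(T_j)$ control every such average.
\end{corx}

Case (iii) reduces to Liu's theorem, and case (i) is in \cite{FK}. An example of case (iv) is $t^2-t,\ t^2,\ t^2+t$, for which $U^5$ is needed in all three coordinates.

\subsection{Outline of the proofs}
We begin as in \cite{Liu}. By \cite{FK,JM}, each $f_j$ may be assumed to live on a bundle of nilsystems for $T_j$. At a fixed starting point, Leibman's theorem gives a group $H$ under which the limiting measure is invariant. We must show that $H$ contains the $(k+1)$-st commutator subgroup in coordinate $i$.

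Suppose for a moment that all $T_j$ were translations $e^{Y_j}$ in one nilpotent group. If $Y_j'$ is a Galois conjugate of $Y_j$, then $\log(e^{\sum x_jY_j}e^{-\sum x_jY_j'})$ would be a one-point relation modulo the Lie algebra of $H$. Brackets of $r$ such expressions would be $r$-point relations. In a general system, however, the bundle for $T_j$ has no nilpotent structure in the other directions, and these expressions have no meaning.

We give them a meaning by differential algebra. We enlarge the field generated by the coordinates along an orbit, and equip it with derivations. The derivations attached to $T_j$ act as $\ad Y_j$ or $\ad Y_j'$ on the $j$-th Lie algebra. They also act on all the other Lie algebras, and they preserve every rational subspace. The logarithm above then exists as a formal power series. The consistency of the construction rests on Poincar\'e recurrence. That step is modelled on linear disjointness arguments in difference Galois theory \cite{PS} and on Furstenberg's proof of the Borel density theorem \cite{Fu}.

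For the lower bound, we turn a relation into functions on a group of triangular matrices with tensor entries.

\subsection{Organization}
Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:rel} studies relations, and Section~\ref{sec:der} constructs the derivations. The upper bound is proved in Section~\ref{sec:upper} and the lower bound in Section~\ref{sec:lower}. Section~\ref{sec:cons} contains the consequences.

\section{Preliminaries}\label{sec:prelim}

We write $Tf=f\circ T$ and $e(t)=\exp(2\pi it)$. From now on the $p_j$ are as in Theorem~\ref{thm:main}.

\subsection{Host--Kra factors}
The following facts are standard \cite{HKbook,FK}. We have $\HK_k(T^q)=\HK_k(T)$, and this factor contains the $T^q$-invariant sets. The condition $\E(f\mid\HK_k(T))=0$ is preserved by $T$ and by conditional expectation onto a factor of $T$. For $k\ge1$, it holds if and only if it holds on almost every ergodic component. The same is true for $k=0$ when these components are totally ergodic.

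\begin{theorem}[{\cite[Theorem~2.8]{FK}}]\label{thm:FK}
There is $s\ge1$ such that, in every system, $\HK_s(T_j)$ is characteristic at $j$ for each $j\in[\ell]$.
\end{theorem}

A \emph{nilsystem bundle} is a countable disjoint union of pieces $\Omega\times G/\Gamma$, each with the product of a finite measure on $\Omega$ and Haar measure. On each piece the transformation is $(\omega,z)\mapsto(\omega,\tau(\omega)z)$, where $\tau$ is measurable and $\tau(\omega)$ acts ergodically on the nilmanifold $G/\Gamma$ for almost every $\omega$.

\begin{theorem}[{\cite[Theorem~1.2]{JM}}]\label{thm:JM}
For any invertible measure-preserving $T$ and $s\ge1$, the factor $\HK_s(T)$ is generated by an increasing sequence of nilsystem bundle factors.
\end{theorem}

\subsection{Nilmanifolds}
Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$. The lattice defines a rational form $\fg_\Q$ of the Lie algebra $\fg$. We always use exponential coordinates in a rational basis, so the group law is polynomial over $\Q$. A closed connected subgroup $H$ is \emph{rational} if its Lie algebra is defined over $\Q$. This happens exactly when $H\Gamma/\Gamma$ is compact, and then $H\Gamma$ agrees with $H$ near the identity.

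\begin{theorem}[{\cite[Theorem~B]{Leib}}]\label{thm:L}
Let $g(n)$ be a polynomial sequence in $G$. There are $q\ge1$, a closed connected subgroup $H$, and compact orbits $Hz_0,\dots,Hz_{q-1}$ in $G/\Gamma$ such that $g(qn+b)\Gamma$ lies in $Hz_b$ and is equidistributed there.
\end{theorem}

If $g(0)=1$, then $Hz_0=H\Gamma/\Gamma$. Hence $H$ is rational and $g(qn)\in H\Gamma$ for all $n$.

Let $A=e^D$ be a unipotent automorphism of $G$ preserving $\Gamma$. A map $z\mapsto gA(z)$ of $M=G/\Gamma$ is called an \emph{affine nilsystem}. Put
\[
\ff_1=\fg,\qquad \ff_{m+1}=[\fg,\ff_m]+D\ff_m,\qquad N_m=\exp\ff_m .
\]
For $m\ge2$, $N_m$ is the $m$-th term of the lower central series of $G\rtimes\langle A\rangle$. The $N_m$ are rational and normal, and $[N_m,N_{m'}]\subseteq N_{m+m'}$. Let $P_k$ be the operator of averaging over the $N_{k+1}$-orbits in $M$. It preserves continuity.

An affine nilsystem with a dense orbit is ergodic. An ergodic one is totally ergodic, and for all $k\ge0$ it satisfies
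\begin{equation}\label{eq:Zk}
\E(f\mid\HK_k)=P_kf;
\end{equation}
see \cite[Chapters~11 and~12]{HKbook}. An \emph{affine bundle} is a product $\Omega\times M$ with the map $(\omega,z)\mapsto(\omega,g(\omega)A(z))$, where $A$ is fixed and almost every fibre is ergodic.

\section{Polynomial relations}\label{sec:rel}

Definition~\ref{def:rel} also makes sense for $p_j\in\Q[t]$. From an $r$-point relation we obtain one with fewer points by setting $y_a=0$ and giving numerical values to $x_{a,1},\dots,x_{a,\ell}$. We call this \emph{freezing} the point $a$. If a monomial of $Q_i$ contains none of the variables $x_{a,i}$ for $a$ in some set, we can freeze these points so that its part in the variables $x_{\cdot,i}$ keeps a nonzero coefficient.

\begin{lemma}\label{lem:elem}
\begin{enumerate}[\rm(i)]
\item The numbers $\kappa_i$ do not change if each $p_j$ is multiplied by a nonzero rational, or if all $p_j$ are replaced by $p_j\circ f-p_j(f(0))$ for one nonconstant $f\in\Q[t]$.
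\item Suppose that the $\ell$ polynomials $p_j(y_1)\cdots p_j(y_m)$ are linearly independent. Then $\kappa_i=0$ if $m=1$, and $\kappa_i$ is the supremum over $(m-1)$-point relations if $m\ge2$. The hypothesis holds for $m=\max(1,\ell-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), rescale the variables $x_{a,j}$ in the first case. In the second, translate the $Q_j$ and use that $f$ takes infinitely many values.

For (ii), differentiate \eqref{eq:rel} in $m$ distinct variables $y_a$, say $y_1,\dots,y_m$. With $R_j=\partial_{x_{1,j}}\cdots\partial_{x_{m,j}}Q_j$, we get
\[
\sum_{j=1}^\ell p_j'(y_1)\cdots p_j'(y_m)\,R_j\bigl(x+p_j(y)e_j\bigr)=0 .
\]
If some $R_j\neq0$, the terms of top degree in $x$ give a linear dependence among the products $p_j'(y_1)\cdots p_j'(y_m)$. Integration contradicts the hypothesis. So each monomial of $Q_i$ contains fewer than $m$ of the variables $x_{a,i}$, and we can freeze the remaining points.

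For the last claim, let $\ell\ge2$ and fix $j$. For each $j'\ne j$ choose a linear functional that kills $p_{j'}$ but not $p_j$. Their tensor product kills all the products except the $j$-th.
\end{proof}

A \emph{formal relation} is a tuple of formal power series in $x$ that satisfies \eqref{eq:rel}. This makes sense because $p_j(0)=0$. Let $R=\C[\xi_{a,j}]$ act on power series by $\xi_{a,j}=\partial/\partial x_{a,j}$. Let $\mathbf e_0,\dots,\mathbf e_\ell$ be the standard basis of $R^{\ell+1}$. Let $W\subseteq R^{\ell+1}$ be the submodule generated by the coefficients, in $y$, of
\[
\mathbf e_0+\sum_{j=1}^\ell\exp\Bigl(\sum_{a=1}^rp_j(y_a)\xi_{a,j}\Bigr)\mathbf e_j .
\]
By Taylor's formula, $(Q_j)$ is a formal relation exactly when $\sum_jw_jQ_j=0$ for all $w\in W$.

\begin{proposition}\label{prop:formal}
Fix $r$ and $i\in[\ell]$, and let $\xi^\alpha$ be a monomial in $\xi_{1,i},\dots,\xi_{r,i}$. The following are equivalent.
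\begin{enumerate}[\rm(a)]
\item $\xi^\alpha Q_i=0$ for every $r$-point relation.
\item $\xi^\alpha\mathbf e_i\in W$.
\item $\xi^\alpha Q_i=0$ for every formal $r$-point relation.
\end{enumerate}
\end{proposition}

\begin{proof}
Only (a)$\Rightarrow$(b) needs proof. Suppose that $\xi^\alpha\mathbf e_i\notin W$. By Krull's intersection theorem, there are a maximal ideal $\mathfrak n$ of $R$, an integer $N$, and a linear functional $\Lambda$ that kills $W+\mathfrak n^NR^{\ell+1}$ but not $\xi^\alpha\mathbf e_i$. Let $\eta$ be the point corresponding to $\mathfrak n$. The series $\Lambda(e^{\xi\cdot x}\mathbf e_j)$ have the form $S_j(x)e^{\eta\cdot x}$ with $S_j$ a polynomial. They form a formal relation, and $\xi^\alpha(S_ie^{\eta\cdot x})\ne0$. Hence
\[
\sum_{j=0}^\ell S_j\bigl(x+p_j(y)e_j\bigr)e^{\theta_j(y)}=0,\qquad \theta_0=0,\quad\theta_j(y)=\sum_a\eta_{a,j}p_j(y_a).
\]

By pairwise independence, two of the $\theta_j$ agree only if both are zero. Exponentials of distinct polynomials without constant term are linearly independent over the polynomials. So $S_j=0$ whenever $\theta_j\ne0$, and $(S_j)$ satisfies \eqref{eq:rel}. Since $S_i\ne0$, all $\eta_{a,i}$ vanish, and therefore $\xi^\alpha S_i\ne0$. A complex solution of \eqref{eq:rel} is a linear combination of rational ones, so (a) fails.
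\end{proof}

\begin{remark}\label{rem:alg}
The inequality $\kappa_i\le k$ is decidable. Take $r=\max(1,\ell-2)$. By Lemma~\ref{lem:elem} and Proposition~\ref{prop:formal}, we must test whether $\xi^\alpha\mathbf e_i\in W$ for all $|\alpha|=k+1$. Let $\nabla_a$ act on the $j$-th coordinate of $R[y]^{\ell+1}$ as $\partial_{y_a}+p_j'(y_a)\xi_{a,j}$, and on the coordinate $0$ as $\partial_{y_a}$. Then $W$ is generated by the vectors $\nabla^\beta(1,\dots,1)$ at $y=0$. The $R[y]$-modules spanned by the $\nabla^\beta(1,\dots,1)$ with $|\beta|\le m$ increase with $m$, and they are constant once two consecutive ones agree. Gr\"obner bases over $\Q$ therefore give generators of $W$ and decide membership.
\end{remark}

\section{Derivations along orbits}\label{sec:der}

Fix a system, and write $T^m=T_1^{m_1}\cdots T_\ell^{m_\ell}$. We remove countably many invariant null sets without comment. The functions in this section need not be measurable. Only their algebraic relations are required to be.

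\subsection{Tame families}
\begin{definition}
A countable family $\B$ of functions $X\to\C$ is \emph{tame} if it is invariant under all $T^m$, and the set $\{P(F_1,\dots,F_n)=0\}$ is measurable for all $F_1,\dots,F_n\in\B$ and all rational polynomials $P$. Put
\[
K_x(\B)=\Q\bigl(F(x):F\in\B\bigr).
\]
This countable field depends only on the orbit of $x$. A \emph{section} of $\B$ is a function which, on each part of some countable measurable partition of $X$, agrees with a rational function over $\Q$ of members of $\B$.
\end{definition}

Sections form a ring, and their zero sets are measurable. Adjoining countably many sections and their shifts to $\B$ preserves tameness and does not change the fields.

A section $u$ is \emph{$T_j$-unipotent} if, for some $d$, the sequence $t\mapsto u(T_j^tx)$ is a polynomial of degree at most $d$ for almost every $x$. Let $L_ju(x)$ be the derivative of this polynomial at $0$. Thus $L_j=\log T_j$, and $L_ju$ is a finite rational combination of shifts of $u$. The operator $L_j$ is a derivation of the ring of $T_j$-unipotent sections, and it commutes with all $T^m$. By Poincar\'e recurrence,
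\begin{equation}\label{eq:local}
L_ju=0\quad\text{almost everywhere on }\{u=0\}.
\end{equation}

Let $\B\subseteq\B'$ be tame. A \emph{derivation from $\B$ to $\B'$} is a family of derivations $\partial_x:K_x(\B)\to K_x(\B')$, depending only on the orbit of $x$, such that $\partial F:x\mapsto\partial_x(F(x))$ is a section of $\B'$ for each $F\in\B$. It maps sections to sections and commutes with all $T^m$. We call it \emph{$j$-adapted} if $\partial u=L_ju$ almost everywhere for each $T_j$-unipotent section $u$ of $\B$.

\begin{lemma}\label{lem:extend}
Let $\B_0\subseteq\B$ be tame, and let $\partial$ be a $j$-adapted derivation from $\B_0$ to $\B$. Then $\partial$ extends to a $j$-adapted derivation from $\B$ to some tame family $\B'\supseteq\B$.
\end{lemma}

\begin{proof}
Write $T=T_j$, $L=L_j$, $K_x^0=K_x(\B_0)$ and $K_x=K_x(\B)$.

\smallskip\noindent\textbf{Step 1: countably many conditions suffice.}
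Let $\varrho$ be a rational function of members of $\B$. Consider the sets $\{u=\varrho\}$, where $u$ is a $T$-unipotent section of $\B$. By exhaustion, countably many of them cover every other one up to a null set. Choose such sections for each $\varrho$, and let $\mathcal U$ be the unital $\Q$-algebra generated by all their shifts. It is countable. Every $T$-unipotent section agrees with members of $\mathcal U$ on the parts of a countable measurable partition. By \eqref{eq:local}, it is enough to extend $\partial$ so that it equals $L$ on $\mathcal U$.

\smallskip\noindent\textbf{Step 2: the conditions are consistent.}
We claim that for almost every $x$ the rule
\begin{equation}\label{eq:rule}
\sum_\alpha f_\alpha u_\alpha(x)\longmapsto\sum_\alpha\bigl(\partial_x(f_\alpha)u_\alpha(x)+f_\alpha\,Lu_\alpha(x)\bigr),\qquad f_\alpha\in K_x^0,\ u_\alpha\in\mathcal U,
\end{equation}
is well defined. A finite subset of $\mathcal U$ lies in a finite-dimensional $T$-invariant $\Q$-subspace. Choose a basis of this subspace, written as a column $u=(u_1,\dots,u_n)$, with $Tu=Uu$ for a lower unitriangular rational matrix $U$. Put
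\[
\mathcal V_x=\{f\in(K_x^0)^n:f\cdot u(x)=0\},\qquad\text{so that}\quad \mathcal V_{T^tx}=\mathcal V_xU^{-t}.
\]

Let $I(x)$ be the set of $\alpha$ such that $u_\alpha(x)$ lies in the $K_x^0$-span of the $u_\beta(x)$ with $\beta<\alpha$. The map $x\mapsto I(x)$ is measurable by tameness, and $T$-invariant because $U$ is triangular. Restrict to a set on which $I(x)=I$. The space $\mathcal V_x$ has a unique basis $f^\alpha(x)$, $\alpha\in I$, whose entries in the columns $I$ form the identity matrix. Moreover, $f^\alpha_\beta=0$ for $\beta>\alpha$. The entries of $f^\alpha$, extended by zero, are sections of $\B_0$: it is a measurable condition that a given tuple of rational functions equals $f^\alpha(x)$.

The rows $f^\alpha(x)U^{-t}$ form a basis of $\mathcal V_{T^tx}$. Their entries are polynomial in $t$, and their columns $I$ form a unitriangular matrix. Multiplying by the inverse of this matrix gives the rows $f^\alpha(T^tx)$. These are therefore polynomial in $t$, of bounded degree. Hence the entries of $f^\alpha$ are $T$-unipotent sections of $\B_0$, and $\partial f^\alpha=Lf^\alpha$ by hypothesis. Applying $L$ to $f^\alpha\cdot u=0$ gives
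\[
(\partial f^\alpha)\cdot u+f^\alpha\cdot Lu=0 .
\]
By the Leibniz rule, the same identity holds for every $f\in\mathcal V_x$. This proves the claim.

Thus \eqref{eq:rule} defines a derivation on the subfield $M_x\subseteq K_x$ generated by $K_x^0$ and the values $u(x)$, $u\in\mathcal U$. It depends only on the orbit of $x$, since $\mathcal U$ is shift-invariant.

\smallskip\noindent\textbf{Step 3: a generic extension is tame.}
For each orbit choose a transcendence basis of $K_x$ over $M_x$. Send its elements to complex numbers that are algebraically independent over $K_x$. This defines an extension $\partial_x':K_x\to\C$. Let $\B'$ consist of $\B$ and the functions $\partial'F$, $F\in\B$. It remains to show that $\B'$ is tame.

We may assume that $\B=\{F_1,F_2,\dots\}$ contains $\mathcal U$ and $\partial\B_0$. Derivations $K_x\to\C$ that extend \eqref{eq:rule} correspond to the solutions $z=(z_n)$ of the following linear equations:
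\begin{itemize}
\item $\sum_n(\partial_nS)(F(x))z_n=0$ for each rational polynomial $S$ with $S(F(x))=0$, where $\partial_nS$ is the $n$-th partial derivative;
\item $z_n=\partial F_n(x)$ for $F_n\in\B_0$, and $z_n=LF_n(x)$ for $F_n\in\mathcal U$.
\end{itemize}
The solutions depend affinely, with coefficients in $K_x$, on the values on the transcendence basis. So a rational polynomial $P$ vanishes at $(F(x),\partial'F(x))$ if and only if $P(F(x),z)=0$ for every solution $z$.

Only finitely many $z_n$ occur in $P$. By linear algebra, the projection of the solution set to these coordinates is already determined by finitely many equations. Hence $P$ vanishes if and only if there is a finite list of equations of the above form such that the corresponding $S(F(x))$ are zero and $P(F(x),\cdot)$ vanishes on the solutions of the list. There are countably many lists. For each, Chevalley's theorem shows that this condition is a Boolean combination of polynomial equations over $\Q$ in finitely many $F_n(x)$. It is therefore measurable.
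\end{proof}

\subsection{Application to nilpotent groups}
For $j\in[\ell]$, let $\widetilde G_j$ be a connected, simply connected nilpotent Lie group, with lattice $\widetilde\Gamma_j$ and Lie algebra $\widetilde\fg_j$. Suppose that measurable maps $c_j$, $\Theta_j$, $\gamma_j$ from $X$ to $\widetilde G_j$, $\widetilde\fg_j$, $\widetilde\Gamma_j$ satisfy
\begin{equation}\label{eq:model}
\Theta_j(T_jx)=\Theta_j(x),\qquad c_j(T_jx)=e^{\Theta_j(x)}c_j(x)\gamma_j(x)^{-1}.
\end{equation}
Nothing is assumed about their behaviour under the other transformations. Put $Y_j=\Ad(c_j)^{-1}\Theta_j$. Fix a sequence $\sigma_0=\mathrm{id},\sigma_1,\sigma_2,\dots$ in $\mathrm{Gal}(\Qb/\Q)$ all of whose tails are dense.

\begin{proposition}\label{prop:der}
For almost every $x$ there exist:
\begin{itemize}
\item fields $K^0\subseteq K\subseteq\C$, where $K^0$ contains $\Qb$ and the coordinates of all $Y_j(x)$;
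\item embeddings $\iota_\nu:K^0\to K$ extending $\sigma_\nu$, with $\iota_0=\mathrm{id}$, whose images are algebraically independent over $\Qb$;
\item derivations $\partial_{\nu,j}$ of $K$, for $\nu\ge0$ and $j\in[\ell]$;
\item Lie algebras $\fL_j\subseteq\widetilde\fg_{j,\Q}\otimes K$ over $\Q$ which contain all $Y_j^\nu=\iota_\nu(Y_j(x))$ and are invariant under all these derivations.
\end{itemize}
They satisfy, for all $\nu$ and all $j,j'\in[\ell]$,
\begin{equation}\label{eq:der}
\partial_{\nu,j'}Y_j^\nu=0,\qquad \partial_{\nu,j}Z=[Y_j^\nu,Z]\quad(Z\in\fL_j).
\end{equation}
Embeddings and derivations act on coordinates.
\end{proposition}

\begin{proof}
Let $\B^0$ consist of the constants in $\Qb$ and the coordinates of all $c_j\circ T^m$ and $\Theta_j\circ T^m$. Put $K^0=K_x(\B^0)$. On each orbit, choose embeddings $\iota_\nu:K^0\to\C$ extending $\sigma_\nu$, with $\iota_0=\mathrm{id}$ and algebraically independent images. Let $\B^\nu=\{\iota_\nu F:F\in\B^0\}$.

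The union of the $\B^\nu$ is tame. To see this, take a finite tuple $F$ from $\B^0$, and let $\mathcal Y_x$ be the Zariski closure of $F(x)$ over $\Qb$. The map $x\mapsto\mathcal Y_x$ is measurable and has countably many values. A rational polynomial vanishes at $(\iota_0F(x),\dots,\iota_\nu F(x))$ exactly when it vanishes on $\sigma_0\mathcal Y_x\times\dots\times\sigma_\nu\mathcal Y_x$.

Sections of $\B^0$ are measurable functions. By Poincar\'e recurrence, a measurable function that is polynomial along $T_j$-orbits is $T_j$-invariant. Applying $\iota_\nu$, we see that every $T_j$-unipotent section of $\B^\nu$ is $T_j$-invariant. So the zero derivation on $\B^\nu$ is $j$-adapted. Call it $\partial_{\nu,j}$.

Starting from $\bigcup_\nu\B^\nu$, apply Lemma~\ref{lem:extend} to these derivations one at a time, returning to each pair $(\nu,j)$ infinitely often. We obtain an increasing sequence of tame families. Let $K$ be the union of their fields at $x$. Every $\partial_{\nu,j}$ is now a derivation of $K$, is $j$-adapted on each family, and kills $\B^\nu$. This gives the first identity in \eqref{eq:der}.

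Consider the smallest $\Q$-Lie algebra of functions $X\to\widetilde\fg_j\otimes\C$ that contains all $\iota_\nu Y_j$ and is closed under all the derivations. It is countable. Let $\fL_j$ be its set of values at $x$. Every function $Z$ in it satisfies
\[
Z(T_jx)=\Ad(\gamma_j(x))Z(x).
\]
Indeed, this holds for $Y_j$ by \eqref{eq:model}. It is preserved by brackets. It is also preserved by the embeddings and derivations, because they are constant along orbits and $\Ad(\gamma_j(x))$ is rational.

Put $c=\iota_\nu c_j$, $\Theta=\iota_\nu\Theta_j$ and $\widehat Z=\Ad(c)Z$. The pair $c,\Theta$ also satisfies \eqref{eq:model}, so $\widehat Z(T_j^tx)=e^{t\ad\Theta(x)}\widehat Z(x)$. The coordinates of $\widehat Z$ are therefore $T_j$-unipotent sections, and $\partial_{\nu,j}\widehat Z=[\Theta,\widehat Z]$. Since $\partial_{\nu,j}$ kills the coordinates of $c$, we get
\[
\partial_{\nu,j}Z=\Ad(c)^{-1}[\Theta,\widehat Z]=[\iota_\nu Y_j,Z].\qedhere
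\]
\end{proof}

\section{The upper bound}\label{sec:upper}

\subsection{Two lemmas on Lie algebras}
Given elements $Y_i^\nu$ of a Lie algebra, define $\omega_{\nu,m}$ by
\[
\log\bigl(e^{tY_i^0}e^{-tY_i^\nu}\bigr)=\sum_{m\ge1}t^m\omega_{\nu,m}.
\]
An iterated bracket of $\omega_{\nu_1,m_1},\dots,\omega_{\nu_r,m_r}$, with $r\ge1$, is said to have \emph{weight} $m_1+\dots+m_r$.

\begin{lemma}\label{lem:potential}
Let $\fL_1,\dots,\fL_\ell$ be Lie algebras over $\Q$, with derivations $\partial_{\nu,j}$ acting on each of them and elements $Y_j^\nu\in\fL_j$ satisfying \eqref{eq:der}. Let $\fh\subseteq\bigoplus_j\fL_j$ be a subalgebra invariant under all $\partial_{\nu,j}$. Assume that, for every $\nu$, it contains the coefficients of the series
\begin{equation}\label{eq:hyp}
\Bigl(\log\bigl(e^{p_j(y)Y_j^0}e^{-p_j(y)Y_j^\nu}\bigr)\Bigr)_{j\in[\ell]}.
\end{equation}
If $\kappa_i\le k$, then every bracket of the $\omega_{\nu,m}$ of weight greater than $k$, placed in coordinate $i$, lies in $\fh$.
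\end{lemma}

\begin{proof}
Let $\mathfrak F$ be the free Lie algebra over $\Q$ on letters $a_{\nu,j}$. It acts on each $\fL_j$ through the derivations. Define a homomorphism $\rho_j:\mathfrak F\to\fL_j\rtimes\mathfrak F$ by
\[
\rho_j(a_{\nu,j})=Y_j^\nu,\qquad\rho_j(a_{\nu,j'})=a_{\nu,j'}\quad(j'\ne j),
\]
and put $\rho=(\rho_j)_j$. By \eqref{eq:der}, $\rho_j(a)$ and $a$ act in the same way on $\fL_j$ for every $a\in\mathfrak F$. Hence $\fh$ is an ideal of the subalgebra $\fh+\rho(\mathfrak F)$ of $\bigoplus_j(\fL_j\rtimes\mathfrak F)$.

We work with Lie series without constant term, which form a group under the Baker--Campbell--Hausdorff product. For $u=(u_1,\dots,u_\ell)$, put
\[
g_\nu(u)=e^{u_1a_{\nu,1}}\cdots e^{u_\ell a_{\nu,\ell}},\qquad \Omega_\nu(u)=\log\bigl(g_0(u)g_\nu(u)^{-1}\bigr)\in\mathfrak F[[u]].
\]
By the first identity in \eqref{eq:der}, $Y_j^\nu$ commutes with every $\rho_j(a_{\nu,j'})$. So $\rho_jg_\nu(u+te_j)=\rho_jg_\nu(u)\,e^{tY_j^\nu}$, and
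\begin{equation}\label{eq:shift}
\exp\rho_j\Omega_\nu(u+te_j)=\rho_jg_0(u)\cdot e^{tY_j^0}e^{-tY_j^\nu}\cdot\rho_jg_\nu(u)^{-1}.
\end{equation}
Take $t=p_j(y)$ in coordinate $j$. By hypothesis, the middle factors form an element of $\exp\fh[[y]]$. Since $\fh$ is an ideal,
\[
\bigl(\rho_j\Omega_\nu(u+p_j(y)e_j)\bigr)_j\equiv\rho\,\Omega_\nu(u)\pmod{\fh[[u,y]]},
\]
and both sides have coefficients in $\fh+\rho(\mathfrak F)$.

Now let $x_1,\dots,x_r$ be the rows of the array $x$, and let $B(x)$ be an iterated bracket of $\Omega_{\nu_1}(x_1),\dots,\Omega_{\nu_r}(x_r)$. Taking the bracket of $r$ such congruences, each with its own variable $y_a$, gives
\[
\bigl(\rho_jB(x+p_j(y)e_j)\bigr)_j\equiv\rho\,B(x)\pmod{\fh[[x,y]]}.
\]
Let $\varphi=\sum_j\varphi_j$ be a $\Q$-linear functional on $\bigoplus_j(\fL_j\rtimes\mathfrak F)$ that kills $\fh$. Then $Q_j=\varphi_j(\rho_jB)$ and $Q_0=-\sum_{j\ge1}Q_j$ form a formal relation. By Proposition~\ref{prop:formal}, $\deg_iQ_i\le k$.

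Set $x_a=t_ae_i$ for all $a$. By \eqref{eq:shift} at $u=0$, the coefficient of $t_1^{m_1}\cdots t_r^{m_r}$ in $\rho_iB$ is the corresponding bracket of the $\omega_{\nu_a,m_a}$. So $\varphi_i$ kills this bracket when its weight exceeds $k$. As $\varphi$ was arbitrary, the lemma follows.
\end{proof}

In the next lemma, $\fg$, $D$ and $\ff_m$ are the complexified data of an affine nilsystem, and brackets are taken in $\fg\rtimes\C D$.

\begin{lemma}\label{lem:generate}
Let $Y_i^\nu\in D+\fg$, and suppose that the elements $s_\nu=Y_i^0-Y_i^\nu$ span $\fg/\ff_2$. Then $\ff_{k+1}$ is contained in the complex span of the brackets of the $\omega_{\nu,m}$ of weight greater than $k$.
\end{lemma}

\begin{proof}
Put $\mathcal N=\ad Y_i^0$, and give $\mathcal N^{m-1}s_\nu$ weight $m$. Substitute $Y_i^\nu=Y_i^0-s_\nu$ in the Baker--Campbell--Hausdorff formula. This shows that $\omega_{\nu,m}-\mathcal N^{m-1}s_\nu/m!$ is a combination of brackets of total weight $m$, each containing at least two elements $\mathcal N^bs_\nu$. By induction on $m$, the element $\mathcal N^{m-1}s_\nu$ is a combination of brackets of the $\omega$'s of weight $m$.

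Let $\mathfrak s_m\subseteq\ff_m$ be the span of the brackets of weight $m$ in the elements $\mathcal N^bs_\nu$. We have
\[
\ff_1=\mathfrak s_1+\ff_2,\qquad \ff_{m+1}=\mathcal N\ff_m+[\ff_1,\ff_m],\qquad \mathcal N\mathfrak s_m+[\mathfrak s_1,\mathfrak s_m]\subseteq\mathfrak s_{m+1}.
\]
By induction, $\ff_m=\mathfrak s_m+\ff_{m+1}$ for all $m$. Nilpotency gives $\ff_{k+1}=\sum_{m>k}\mathfrak s_m$.
\end{proof}

\subsection{Affine bundles}
\begin{proposition}\label{prop:bundle}
For each $j$, let $E_j$ be a $T_j$-invariant set on which $T_j$ has an affine bundle $\Omega_j\times M_j$ as a factor. Let $f_j$ be a bounded function on this bundle, regarded as a function on $X$ that vanishes off $E_j$. If $\kappa_i\le k$ and $P_kf_i=0$, then $A_N(f_1,\dots,f_\ell)\to0$ in $L^2(\mu)$.
\end{proposition}

\begin{proof}
Write $M_j=G_j/\Gamma_j$, with automorphism $e^{D_j}$. Put $\widetilde G_j=G_j\rtimes e^{\R D_j}$ and $\widetilde\Gamma_j=\Gamma_j\rtimes e^{\Z D_j}$. Then $M_j$ is a closed subset of $\widetilde G_j/\widetilde\Gamma_j$. On the fibre through $x\in E_j$, the affine map is the translation by $e^{\Theta_j(x)}$ for some $\Theta_j(x)\in D_j+\fg_j$. Let $c_j(x)\in G_j$ be a measurable lift of the $M_j$-coordinate of $x$. Off $E_j$, put $c_j=1$ and $\Theta_j=D_j$. Then \eqref{eq:model} holds with a suitable $\gamma_j$. For $x\in E_j$, the $M_j$-coordinate of $T_j^tx$ is $c_j(x)e^{tY_j(x)}\widetilde\Gamma_j$.

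Fix $x\in\bigcap_jE_j$ such that Proposition~\ref{prop:der} applies and the $i$-th fibre is ergodic. Apply Theorem~\ref{thm:L} to
\[
g(n)=\bigl(e^{p_j(n)Y_j(x)}\bigr)_j\in\prod_j\widetilde G_j .
\]
We obtain an integer $q$ and a rational subgroup $H$. Let $\fh_\Q$ be its rational Lie algebra.

\smallskip\noindent\textbf{Claim 1.} \emph{The algebra $\fh=(\fh_\Q\otimes K)\cap\bigoplus_j\fL_j$ satisfies the hypotheses of Lemma~\ref{lem:potential}.}

It is invariant under the derivations because $\fh_\Q$ is rational. For $n\in q\Z$, write $g(n)=h\gamma$ with $h\in H$ and $\gamma$ in the lattice. The coordinates of $\gamma$ are rational, so those of $h$ lie in $K^0$. Then
\[
g(n)\,\iota_\nu(g(n))^{-1}=h\,\iota_\nu(h)^{-1}\in\exp(\fh_\Q\otimes K).
\]
The logarithm of the left side is the polynomial \eqref{eq:hyp} evaluated at $n$. As this holds for infinitely many $n$, its coefficients lie in $\fh_\Q\otimes K$. They also lie in $\bigoplus_j\fL_j$, being rational Lie polynomials in the $Y_j^\nu$.

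\smallskip\noindent\textbf{Claim 2.} \emph{The elements $Y_i^0-Y_i^\nu$ span $(\fg_i/\ff_2)\otimes\C$.}

Let $\beta$ be the class of $Y_i(x)-D_i$ in $\fg_i/\ff_2$. The $i$-th fibre induces the rotation by $\beta$ on the torus $N_2\backslash M_i$. This rotation is ergodic, so $\beta$ lies in no proper rational affine subspace.

If the claim fails, the vectors $\beta-\iota_\nu\beta$ span a proper subspace. Those with $\nu\le\nu_0$ already span it, for some $\nu_0$. So all $\iota_\nu\beta$ lie in an affine hyperplane defined over the field $K'$ generated by the $\iota_\nu(K^0)$ with $\nu\le\nu_0$. Let $\mathcal Y$ be the Zariski closure of $\beta$ over $\Qb$. For $\nu>\nu_0$, the point $\iota_\nu\beta$ is a generic point of $\sigma_\nu\mathcal Y$ over $K'$. Hence the hyperplane contains every Galois conjugate of $\mathcal Y$. The union of these conjugates is defined over $\Q$. Its affine span is thus a proper rational affine subspace containing $\beta$, a contradiction.

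\smallskip
By the two claims and Lemmas~\ref{lem:potential} and~\ref{lem:generate}, $H$ contains the group $N_{k+1}$ of $G_i$, placed in coordinate $i$. This subgroup is normal. So the limiting distribution of $(c_j(x))_j\,g(n)$ on $\prod_jM_j$ is invariant under it.

Suppose that each $f_j'$ has the form $b_j(\omega)v_j(z)$, with $b_j$ bounded and $v_j$ continuous. The invariance shows that
\[
A_N(f_1',\dots,f_i'-P_kf_i',\dots,f_\ell')\longrightarrow0
\]
almost everywhere on $\bigcap_jE_j$. Off this set the averages vanish. So the convergence also holds in $L^2$. Such functions span a dense subspace of $L^2$ of each bundle, $P_k$ is a contraction, and
\begin{equation}\label{eq:tele}
\|A_N(f_1,\dots,f_\ell)\|_2\le\|f_j\|_2\prod_{j'\ne j}\|f_{j'}\|_\infty\qquad(j\in[\ell]).
\end{equation}
Approximating one coordinate at a time, we obtain the same limit for all bounded functions on the bundles. This proves the proposition.
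\end{proof}

\subsection{Proof of the upper bound}
\begin{proof}[Proof of {\rm(iii)$\Rightarrow$(i)} in Theorem~\ref{thm:main}]
Let $\kappa_i\le k$ and $\E(f_i\mid\HK_k(T_i))=0$. By Theorems~\ref{thm:FK} and~\ref{thm:JM} and by \eqref{eq:tele}, we may assume that each $f_j$ is measurable with respect to a nilsystem bundle factor of $T_j$, and is supported on finitely many of its pieces. These reductions preserve the hypothesis on $f_i$.

Let $q$ be a common multiple of the numbers of connected components of the nilmanifolds involved. Consider a piece $\Omega\times G/\Gamma$ and a component $M=G^\circ g_0\Gamma/\Gamma$. For almost every $\omega$, the translation $\tau(\omega)^q$ preserves $M$ and is ergodic on it. We can write it measurably as $g(\omega)\gamma(\omega)$, with $g(\omega)\in G^\circ$ and $\gamma(\omega)\in g_0\Gamma g_0^{-1}$. Conjugation by $\gamma(\omega)$ is a unipotent automorphism of $G^\circ$. Partition $\Omega$ according to the countably many values of $\gamma$, and pass to the universal cover of $G^\circ$. This expresses $\Omega\times M$ as a countable union of affine bundles for $T_j^q$.

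On the residue class $b$ modulo $q$, the average \eqref{eq:avg} becomes an average for the transformations $T_j^q$, the functions $T_j^{p_j(b)}f_j$, and the integer polynomials
\[
\bigl(p_j(qt+b)-p_j(b)\bigr)/q .
\]
These have the same $\kappa_i$, by Lemma~\ref{lem:elem}. By multilinearity and \eqref{eq:tele}, we may restrict each function to a single affine bundle. The $i$-th function is still orthogonal to $\HK_k(T_i^q)$, so it is killed by $P_k$, by \eqref{eq:Zk}. Proposition~\ref{prop:bundle} shows that the limit along each residue class is zero.
\end{proof}

\section{Sharpness}\label{sec:lower}

The following proposition gives (ii)$\Rightarrow$(iii) in Theorem~\ref{thm:main}. For $r=1$ the example consists of polynomial phases on a torus, as in \cite[Section~5]{Liu}. For larger $r$ we cut off vertical characters to a small set, in the manner of the Heisenberg example in \cite[Section~7]{Liu}.

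\begin{proposition}\label{prop:sharp}
Suppose that some relation has $\deg_iQ_i=\kappa\ge1$. Then there are commuting unipotent automorphisms $T_1,\dots,T_\ell$ of a nilmanifold, and bounded functions $f_1,\dots,f_\ell$, such that $\E(f_i\mid\HK_{\kappa-1}(T_i))=0$ and the limit of \eqref{eq:avg} is nonzero.
\end{proposition}

\begin{proof}
Choose $\alpha=(\alpha_1,\dots,\alpha_r)$ with $|\alpha|=\kappa$ such that the derivative $\xi^\alpha Q_i$ in the variables $x_{a,i}$ is nonzero. After freezing, we may assume that all $\alpha_a\ge1$. After scaling, we may assume that the $Q_j$ have integer coefficients. Let $d$ bound their degrees.

\smallskip\noindent\emph{The system.}
Let $\mathcal M_\Z$ be the quotient of the group ring $\Z[\Z^\ell]$ by the $(d+1)$-st power of its augmentation ideal. Put $\mathcal M=\mathcal M_\Z\otimes\R$, and let $\delta_v\in\mathcal M_\Z$ be the class of $v\in\Z^\ell$. The linear functionals on $\mathcal M$ are the polynomials of degree at most $d$. So there are functionals $\lambda_j$ on $\mathcal M^{\otimes r}$, integral on $\mathcal M_\Z^{\otimes r}$, with
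\[
\lambda_j(\delta_{x_1}\otimes\dots\otimes\delta_{x_r})=Q_j(x_1,\dots,x_r).
\]

Let $G$ be the group of upper unitriangular matrices, indexed by $0,\dots,r$, whose $(a,b)$ entry lies in $\mathcal M^{\otimes(b-a)}$. Entries are multiplied by the tensor product. Let $\Gamma$ be the lattice of integral matrices. Multiplication by $\delta_{e_j}$ in every tensor factor is a unipotent automorphism $T_j$ of $G$ that preserves $\Gamma$. These automorphisms commute. Let $X=G/\Gamma$ with Haar measure $\mu$, and put $T_0=\mathrm{id}$.

Let $\mathcal W_m\subseteq(\mathcal M^{\otimes m})^{\ell+1}$ be the span of the tuples
\[
\bigl(\delta_{x_1+p_j(y_1)e_j}\otimes\dots\otimes\delta_{x_m+p_j(y_m)e_j}\bigr)_{j=0}^\ell,\qquad x_a\in\Z^\ell,\ y_a\in\Z .
\]
Let $H\subseteq G^{\ell+1}$ consist of the tuples whose $(a,b)$ entries form an element of $\mathcal W_{b-a}$, for all $a<b$. This is a rational subgroup, and it contains $(T_j^{p_j(n)}g)_{j=0}^\ell$ for all $g$ and $n$. Put $\psi_j(g)=\lambda_j(g_{0r})$. The relation says that
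\begin{equation}\label{eq:psi}
\sum_{j=0}^\ell\psi_j(h_j)=0\qquad(h\in H).
\end{equation}

\smallskip\noindent\emph{The functions.}
Let $C$ be the central subgroup of matrices that differ from the identity only in the entry $(0,r)$. Let $U$ be the set of matrices whose other entries above the diagonal have norm less than $\eps$. For small $\eps$, if $g$ and $g\gamma$ lie in $U$ with $\gamma\in\Gamma$, then $\gamma\in C$. We may therefore define
\[
f_j(g\Gamma)=e(\psi_j(g))\quad(g\in U),\qquad f_j=0\ \text{ off }E=U\Gamma/\Gamma .
\]

The group $H'=HC^{\ell+1}$ is rational. Hence $U^{\ell+1}\cap H'\Gamma^{\ell+1}\subseteq H'$ if $\eps$ is small. Suppose that $h\in H$ and $h\gamma\in U^{\ell+1}$ with $\gamma\in\Gamma^{\ell+1}$. Then $\gamma\in H'$. Replacing the $(0,r)$ entries of $\gamma$ by zero gives $\gamma'\in H\cap\Gamma^{\ell+1}$, and $h\gamma'\in H\cap U^{\ell+1}$. By \eqref{eq:psi}, $\prod_jf_j(h_j\Gamma)=1$. It follows that, for every $n$,
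\[
\int f_0\prod_{j=1}^\ell T_j^{p_j(n)}f_j\,d\mu=\mu\Bigl(E\cap\bigcap_{j=1}^\ell T_j^{-p_j(n)}E\Bigr).
\]
The averages of the right side have positive lower limit, by the theorem of Bergelson and Leibman \cite{BL}. So the limit of \eqref{eq:avg} is nonzero.

\smallskip\noindent\emph{Uniformity of $f_i$.}
Write $T=T_i$. Let $G'$ be the smallest closed connected subgroup containing $g^{-1}T^tg$ for all $g\in G$ and $t\in\R$. It is rational and $T$-invariant. The measure $\mu$ is the average of the Haar measures on the invariant sets $gG'\Gamma/\Gamma$. On such a set, $T$ is the affine nilsystem $z\mapsto(g^{-1}Tg)\,T(z)$ of $G'/(G'\cap\Gamma)$.

We claim that this system is ergodic when the coordinates of $g$ are algebraically independent over $\Q$. Apply Theorem~\ref{thm:L} to $g^{-1}T^ng$ in $G'$. We get $q$ and a rational subgroup $G''\subseteq G'$ with $g^{-1}T^{qn}g\in G''\gamma_n$ for some $\gamma_n\in\Gamma$. This condition on $g$ is polynomial over $\Q$, so it holds for all $g\in G$. Taking $g=1$ gives $\gamma_n\in G''$. Thus $G''$ contains $g^{-1}T^tg$ for all $g$ and all $t\in q\Z$, and hence for all real $t$. So $G''=G'$, and the orbit is dense. This proves the claim.

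Let $N_m$ be the groups attached to $G'$ and $T$. For $v\in\mathcal M$, let $u_a(v)$ be the elementary matrix with entry $v$ in position $(a-1,a)$. Then
\[
u_a(v)^{-1}Tu_a(v)=u_a((T-1)v)\in G'=N_1 .
\]
By induction, $u_a((T-1)^{\alpha_a}v)\in N_{\alpha_a}$. Taking the iterated commutator over $a=1,\dots,r$, we find that $N_\kappa$ contains the element of $C$ with entry
\[
w=(T-1)^{\alpha_1}v_1\otimes\dots\otimes(T-1)^{\alpha_r}v_r
\]
for any $v_a\in\mathcal M$. For $v_a=\delta_{x_a}$, the number $\lambda_i(w)$ is a finite difference of $Q_i$ of top order in the variables $x_{a,i}$. It equals $\xi^\alpha Q_i(x)$, which is nonzero for some $x$. After rescaling $v_1$, we have $e(\lambda_i(w))\ne1$.

This central element multiplies $f_i$ by $e(\lambda_i(w))$. Hence $P_{\kappa-1}f_i=0$ on almost every ergodic component. By \eqref{eq:Zk}, $\E(f_i\mid\HK_{\kappa-1}(T_i))=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
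We have proved (iii)$\Rightarrow$(i) and (ii)$\Rightarrow$(iii), and (i)$\Rightarrow$(ii) is trivial. Theorem~\ref{thm:FK} now shows that $\kappa_i$ is finite. The remaining assertions follow from Lemma~\ref{lem:elem}(ii) and Remark~\ref{rem:alg}.
\end{proof}

\section{Consequences}\label{sec:cons}

\subsection{Averages over the primes}
\begin{corollary}\label{cor:primes}
In every system, if $\E(f_i\mid\HK_{\kappa_i}(T_i))=0$ for some $i$, then the averages of $\prod_jT_j^{p_j(p)}f_j$ over the primes $p\le N$ tend to zero in $L^2(\mu)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:elem}(i) and Theorem~\ref{thm:main}, the averages of $\prod_jT_j^{p_j(n)}f_j$ tend to zero along every arithmetic progression. This implies convergence to zero along the primes by \cite[Lemma~6.2]{Liu}, which is a consequence of the comparison theorem of Frantzikinakis, Host and Kra \cite{FHK}.
\end{proof}

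\subsection{First-order factors}
\begin{proof}[Proof of Corollary~\ref{cor:kron}]
Suppose that the squares are independent modulo $V$. A linear dependence among the $p_j(y_1)p_j(y_2)$ can involve only indices in $J$, as one sees by fixing $y_2$. Setting $y_1=y_2$ then shows that it is trivial. By Lemma~\ref{lem:elem}(ii), we need only consider one-point relations.

Assume that $\partial_{x_j}^2Q_j\ne0$ for some $j\in[\ell]$. After applying a common partial derivative to the relation, we may assume that
\[
Q_j=c_jx_j^2+x_jB_j+B_j'\qquad(j\in[\ell]),
\]
where the constants $c_j$ are not all zero and $B_j,B_j'$ do not involve $x_j$. Subtracting from \eqref{eq:rel} its value at $y=0$ gives
\[
\sum_jc_jp_j^2+\sum_j\bigl(2c_jx_j+B_j(x)\bigr)p_j=0 .
\]
Differentiation in $x_j$ shows that $j\in J$ whenever $c_j\ne0$. Also $\sum_jc_jp_j^2\in V$, a contradiction. So all $\kappa_j\le1$.

Conversely, suppose that $\sum_jc_jp_j^2=\sum_ma_mp_m$, with $c\neq0$ supported on $J$. For $j\in J$, write $p_j=\sum_{m\ne j}b_{jm}p_m$. Put
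\[
Q_m=c_mx_m^2-a_mx_m-2\sum_{j\in J\setminus\{m\}}c_jb_{jm}x_jx_m,\qquad Q_0=-\sum_{m=1}^\ell Q_m .
\]
Direct expansion shows that this is a relation. Hence $\kappa_j\ge2$ whenever $c_j\ne0$.
\end{proof}

\subsection{Three polynomials}
\begin{proof}[Proof of Corollary~\ref{cor:three}]
Case (i) follows from Lemma~\ref{lem:elem}(ii). Let $\dim V=2$. The linear relation among the $p_j$ has three nonzero coefficients, so $J=\{1,2,3\}$ and all $\kappa_j\ge1$. Choose a basis $f,g$ of $V$ with $\deg f<\deg g$. The three squares $p_j^2$ form a basis of $\spn\{f^2,fg,g^2\}$. By comparing degrees, this space meets $V$ nontrivially only if $f^2\in V$. So Corollary~\ref{cor:kron} gives (ii).

If $V=\spn\{f,f^2\}$, Lemma~\ref{lem:elem}(i) reduces us to $f=t$. In case (iii), rescaling the $p_j$ and making an affine change of $t$ gives the family $t,t^2,t^2+t$. Its optimal orders are $4,2,2$ by \cite[Corollary~1.2]{Liu}.

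In case (iv), the same operations give $p_j=t^2+b_jt$, with distinct rationals $b_j$ and $b_1+b_2+b_3=0$. Put
\[
\lambda_j^0=\prod_{m\ne j}(b_j-b_m)^{-1},\qquad\langle v\rangle=\sum_j\lambda_j^0v_j .
\]
With products of vectors taken coordinatewise,
\[
\langle1\rangle=\langle b\rangle=\langle b^3\rangle=0,\qquad\langle b^2\rangle=1,\qquad\langle b^4\rangle=\tfrac12\textstyle\sum_jb_j^2>0 .
\]

One-point relations suffice. Differentiating in $y$, we see that they correspond to the polynomial solutions $R_j=\partial_{x_j}Q_j$ of $\sum_jp_j'(y)R_j(x+p_j(y)e_j)=0$. Let $\mathcal R$ be the quotient of $\Q[[\xi_1,\xi_2,\xi_3]]^3$ by the submodule generated by the coefficients of $(p_j'(t)e^{\xi_jp_j(t)})_j$. Let $\fm$ be the maximal ideal. The solutions are the functionals on $\mathcal R$ that kill some $\fm^N\mathcal R$. By Krull's theorem, $\kappa_j$ is the least $n$ with $\xi_j^n\mathbf e_j=0$ in $\mathcal R$.

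The space $\mathcal R/\fm\mathcal R$ is one-dimensional and is spanned by each $\mathbf e_j$. So $\mathcal R$ is isomorphic to a quotient ring $\mathcal O$ of $\Q[[\xi]]$, and the $\mathbf e_j$ correspond to units $\lambda_j\equiv\lambda_j^0\pmod\fm$ with
\begin{equation}\label{eq:gauss}
\sum_j\lambda_j(2t+b_j)e^{\xi_j(t^2+b_jt)}=0 .
\end{equation}
Any quotient of $\Q[[\xi]]$ with units satisfying \eqref{eq:gauss} is a quotient of $\mathcal O$. Modulo $\fm^2$, the coefficients of $t^3$ and $t^2$ give $\langle\xi\rangle\equiv\langle b\xi\rangle\equiv0$, that is, $\xi_1\equiv\xi_2\equiv\xi_3$. Hence $\mathcal O=\Q[\eps]/(\eps^n)$ with $\xi_j=\eps+\eps^2d_j$, and all $\kappa_j$ equal $n$. We show that $n=4$.

Multiply \eqref{eq:gauss} by $e^{-\eps t^2}$. Let $h_{m,j}$ be the coefficient of $t^m$ in $\exp(b_j\xi_jt+\eps^2d_jt^2)$. It is divisible by $\eps^m$. With $h_{-1,j}=0$, the identity becomes
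\[
C_m:=\sum_j\lambda_j\bigl(b_jh_{m,j}+2h_{m-1,j}\bigr)=0\qquad(m\ge0).
\]
As polynomials in $\eps$, $\lambda$ and $d$, we have
\begin{align*}
C_0&=\textstyle\sum_j\lambda_jb_j, & C_2-2\eps C_0&=\eps^2\bigl(\textstyle\sum_j\lambda_j(3b_jd_j+\tfrac12b_j^3)+O(\eps)\bigr),\\
C_1&=2\textstyle\sum_j\lambda_j+O(\eps), & C_3&=\eps^2\bigl(\textstyle\sum_j\lambda_j(2d_j+b_j^2)+O(\eps)\bigr).
\end{align*}

Suppose that $n\ge5$. Then $\langle bd\rangle\equiv0$ and $\langle d\rangle\equiv-\frac12$ modulo $\eps$. So $d_j+\frac12b_j^2$ is independent of $j$ modulo $\eps$. After changing the generator $\eps$, we may assume $d_j\equiv-\frac12b_j^2$. Then
\[
C_5\equiv2\eps^4\bigl\langle\tfrac1{24}b^4+\tfrac12b^2d+\tfrac12d^2\bigr\rangle\equiv-\tfrac16\langle b^4\rangle\eps^4\not\equiv0\pmod{\eps^5},
\]
a contradiction.

Conversely, consider the four equations
\[
C_0=C_1=\eps^{-2}(C_2-2\eps C_0)=\eps^{-2}C_3=0
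\]
in the unknowns $\lambda$ and $d$. At $\eps=0$ they have the solution $\lambda=\lambda^0$, $d=-\frac12b^2$. The Jacobian there is block triangular, with blocks spanned by $b,1$ and by $\lambda^0b,\lambda^0$, so it has rank four. By Hensel's lemma, the solution lifts to $\Q[[\eps]]$. For this lift,
\[
C_4\equiv2\eps^3\bigl\langle\tfrac16b^3+bd\bigr\rangle\equiv0\pmod{\eps^4},
\]
and $C_m$ is divisible by $\eps^4$ for $m\ge5$. So \eqref{eq:gauss} holds in $\Q[\eps]/(\eps^4)$, and $n=4$.
\end{proof}

\end{document}
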